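\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\parskip=\medskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\supp}{supp}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\vp{\varphi}
\allowdisplaybreaks

\begin{document}

\title{A note on the Schr\"odinger maximal function for H\"older data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq 2$ and $s<\frac{n^2}{(n+1)(2n+1)}$ we construct a compactly supported $f\in C^s(\mathbb R^n)$ such that $e^{it\Delta}f(x)$ is unbounded as $t\to0$, for every $x\in\mathbb R^n$. This is the case $p=\infty$ of a result for $W^{s,p}$, $2\leq p\leq\infty$. The case $p=2$ gives divergence at every point in Bourgain's range $s<\frac n{2(n+1)}$.
\end{abstract}

\maketitle

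\section{Introduction}

For an integrable function $f$ on $\mathbb R^n$ and $t>0$, the free Schr\"odinger evolution is the continuous function
\be\label{1.1}
e^{it\Delta}f(x)=(4\pi it)^{-n/2}\int e^{i|x-y|^2/4t}f(y)\,dy .
\ee
Carleson \cite{C} asked how smooth a compactly supported $f$ has to be in order that
\be\label{1.2}
\lim_{t\to0}e^{it\Delta}f(x)=f(x)\quad\text{for almost every }x .
\ee
He posed the question on the line and in the H\"older classes $C^s$, where he obtained \eqref{1.2} for $s>\frac14$ and a counterexample for $s<\frac18$. Later work has mostly concerned the Sobolev spaces $H^s$, and there the answer is known. On the line the condition is $s\geq\frac14$ \cite{C,D-K}. For $n\geq2$, examples of Luc\`a and Rogers \cite{L-R1} and of Demeter and Guo \cite{D-G} rule out $s<\frac n{2(n+2)}$, and Bourgain's example \cite{B} rules out $s<\frac n{2(n+1)}$. Convergence for $s>\frac n{2(n+1)}$ is due to Du, Guth and Li \cite{D-G-L} and to Du and Zhang \cite{D-Z}. The endpoint is obtained in the recent preprints \cite{O1,O2}.

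Bourgain's example says much less about H\"older data. At frequency $R$ it is concentrated in a slab of width $R^{-1/2}$, so that $\|f\|_p\gtrsim R^{\frac14-\frac1{2p}}\|f\|_2$ for $p\geq2$. When smoothness is measured in $L^p$, it can therefore give at best the exponent $\frac{n-1}{4(n+1)}+\frac1{2p}$, which is below $\frac14$ for $p=\infty$. We show that most of this loss can be avoided. We also replace the $L^1$ norm of the maximal function in \cite[Proposition 1]{B} by its infimum. Put
\be\label{1.3}
s(n,p)=\max\Big\{\frac{n-1}{4(n+1)}+\frac1{2p}\ ,\ \frac{n^2}{(n+1)(2n+1)}\Big\}.
\ee

\begin{proposition}\label{P1}
Let $n\geq2$, $2\leq p\leq\infty$ and $s<s(n,p)$, and let $B\subset\mathbb R^n$ be any ball of radius $1$. There are $R_k\to\infty$ and smooth functions $f_k$, supported in $B(0,6\sqrt n)$, such that $\|f_k\|_p\leq1$, $\|\nabla f_k\|_p\leq R_k$ and
\be\label{1.4}
\lim_{k\to\infty}R_k^{-s}\ \inf_{x\in B}\ \sup_{\frac1{2R_k}\leq t\leq\frac1{R_k}}|e^{it\Delta}f_k(x)|=\infty .
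\ee
\end{proposition}

In the next statement $W^{s,\infty}$ stands for the H\"older class $C^s$.

\begin{corollary}\label{C2}
Let $n\geq2$, $2\leq p\leq\infty$ and $0<s<s(n,p)$. There is a compactly supported $f\in W^{s,p}(\mathbb R^n)$ such that
\be\label{1.5}
\limsup_{t\to0^+}|e^{it\Delta}f(x)|=\infty\quad\text{for every }x\in\mathbb R^n .
\ee
\end{corollary}

Since $s(n,2)=\frac n{2(n+1)}$, the case $p=2$ strengthens Bourgain's theorem to divergence everywhere, and its range of $s$ is optimal by \cite{D-G-L,D-Z}. The second term in \eqref{1.3} is the larger one for $p>\frac{2(n+1)(2n+1)}{2n^2+n+1}$, which reads $p>\frac{30}{11}$ in the plane. It equals $\frac{2n}{2n+1}$ times Bourgain's exponent. For every $n\geq2$ it exceeds $\frac n{2(n+2)}$, which is the most that the examples of \cite{L-R1,D-G} can give for any $p\geq2$. In the plane it is $\frac4{15}$. Thus Carleson's sufficient condition, $f\in C^s$ with $s>\frac14$, is insufficient in every dimension $n\geq2$.

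For $p>2$ we do not prove that \eqref{1.3} is the exact threshold. Combined with \cite{D-G-L,D-Z}, Corollary \ref{C2} places the critical exponent for compactly supported H\"older data between $\frac{n^2}{(n+1)(2n+1)}$ and $\frac n{2(n+1)}$. The problem in $W^{s,p}(\mathbb R^n)$ with no condition on the support is a different one; see \cite{P-S-T}.

The idea is to let Bourgain's example take place in a small cube of side $\delta$, and to run it backwards in time. The datum so obtained is bounded and is spread over a thin slab of unit diameter. About $\delta^{-n}$ translates of the cube are needed to cover a unit ball. We choose them so that the corresponding slabs are disjoint, and then the sum of the translated data has the same sup norm as one of them. The travelling slab with arithmetic interference inside it is taken from \cite{B}. Aligning all the phases, in place of evaluating Gauss sums, follows \cite{L-R1,L-R2}. The quadratic phase in \eqref{2.4} amounts to the pseudoconformal transformation, which was used for this problem in \cite{D-G}. Covering by random translates is classical, see \cite{S}.

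\section{An example}

Write $e(z)=e^{2\pi iz}$ and $x=(x_1,x')$, and let $\|z\|_{\mathbb T}$ be the distance from $z$ to $\mathbb Z$. With $\lambda=\frac1{4\pi t}$, formula \eqref{1.1} gives $|e^{it\Delta}f|=|T_\lambda f|$, where
\be\label{2.1}
T_\lambda f(x)=\lambda^{n/2}\int e\big(\tfrac\lambda2|x-y|^2\big)f(y)\,dy .
\ee

Fix $D\geq1$. We will prove Proposition \ref{P1} for $B=B(0,1)$, but with functions supported in the ball of radius $5\sqrt n$ about $(D,0,\ldots,0)$. This is enough. Indeed, if $B=B(z,1)$, take $D=\max(|z|,1)$ and apply a rigid motion which sends $0$ to $z$ and $(D,0,\ldots,0)$ to a point at distance at most $1$ from the origin.

For $0\leq u\leq\frac{n+1}n$ let
\be\label{2.2}
\sigma(u)=\frac{\frac12(n-1+nu)+\frac1p(n+1-nu)}{2(n+1)+u}.
\ee
The values $\sigma(0)$ and $\sigma(\frac{n+1}n)$ are the two terms of \eqref{1.3}. By continuity we may fix $0<u<\frac{n+1}n$ with $\sigma(u)>s$. For a large integer $M$ set
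\be\label{2.3}
\begin{gathered}
r=M^{2(n+1)},\qquad\delta=M^{-u},\qquad R=r/\delta,\\
P=\big\lceil\delta^{-n}(\log M)^2\big\rceil,\qquad A=\delta^{-n/2}M^{(n-1)/2}.
\end{gathered}
\ee
Since $nu<n+1$, we have $P\leq r^{1/2}$ once $M$ is large. Constants below may depend on $n,u,D$, but not on $M$.

Choose a smooth $\vp\geq0$ with $\supp\vp\subset[-\frac1{10},\frac1{10}]$ and $\int\vp=1$. Choose also a smooth $\chi$ with $\supp\chi\subset[-3,3]$ and $\chi=1$ on $[-2,2]$. For $\gamma=(\gamma_2,\ldots,\gamma_n)\in\mathbb T^{n-1}=(\mathbb R/\mathbb Z)^{n-1}$ define
\be\label{2.4}
F_\gamma(y)=e\big(-\tfrac R2|y|^2\big)\,\vp\big(r^{1/2}(y_1-D)\big)\prod_{j=2}^n\chi(y_j)\,G\Big(\gamma_j+\frac{ry_j}M\Big),
\ee
where
$$
G(z)=M^{-1/2}\sum_{\ell=1}^Me\Big(\frac{\ell^2}M+\ell z\Big).
$$
Van der Corput's estimate \cite[Theorem 2.2]{G-K} states that $|\sum_{\ell\leq M}e(h(\ell))|\lesssim M\Lambda^{1/2}+\Lambda^{-1/2}$ if $h''\sim\Lambda$. With $\Lambda=2/M$ it gives $\|G\|_\infty\lesssim1$, and then $\|G'\|_\infty\lesssim M$ by Bernstein's inequality. Hence, uniformly in $\gamma$,
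\be\label{2.5}
|F_\gamma|\lesssim1,\qquad|\nabla F_\gamma|\lesssim R .
\ee

We only use the values
\be\label{2.6}
\lambda=R+\tau,\qquad r\leq\tau\leq5r,
\ee
so that $R\leq\lambda\leq2R$. The integral \eqref{2.1} factors, and
\be\label{2.7}
|T_\lambda F_\gamma(x)|=\lambda^{n/2}\,|I|\prod_{j=2}^n|J_j| .
\ee
Here, after the substitution $y_1=D+r^{-1/2}w$,
\begin{align*}
I&=r^{-1/2}\int e\Big(\frac\tau{2r}w^2+\frac{\tau D-\lambda x_1}{r^{1/2}}\,w\Big)\vp(w)\,dw,\\
J_j&=\int e\Big(\frac\tau2y^2-\lambda x_jy\Big)\chi(y)\,G\Big(\gamma_j+\frac{ry}M\Big)dy .
\end{align*}
Since $\tau/r\leq5$, integration by parts in $I$ gives, for all $x$ and $N$,
\be\label{2.8}
|I|\lesssim_N\Big(1+\frac{|\tau D-\lambda x_1|}{r^{1/2}}\Big)^{-N},\qquad\text{while}\qquad|J_j|\lesssim1 .
\ee
If on the other hand
\be\label{2.9}
|\tau D-\lambda x_1|\leq r^{1/2},
\ee
then the phase in $I$ is at most $\frac1{40}+\frac1{10}=\frac18$ in absolute value on $\supp\vp$. In that case
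\be\label{2.10}
|I|\geq\tfrac12r^{-1/2}.
\ee

Now take $x$ in the box
\be\label{2.11}
Q=[2D\delta,3D\delta]\times[0,\delta]^{n-1}.
\ee
We have $\tau D-\lambda x_1=(D-x_1)(\tau-\tau_*)$, where $\tau_*=Rx_1/(D-x_1)\in[2r,4r]$. So \eqref{2.6} and \eqref{2.9} both hold on the interval $|\tau-\tau_*|\leq r^{1/2}/D$. In this interval we keep only the numbers $\tau=\tau_m$ defined by
\be\label{2.12}
\frac{r^2}{2M^2\tau_m}=m+\frac1M,\qquad m\in\mathbb Z .
\ee
On $[r,5r]$ the derivative of $\tau\mapsto r^2/(2M^2\tau)$ has absolute value at least $1/(50M^2)$. The admissible integers $m$ therefore form a set $W$, depending on $x_1$ but not on $x'$ or $\gamma$, with
\be\label{2.13}
\#W\gtrsim r^{1/2}M^{-2}=M^{n-1}.
\ee

We next evaluate $J_j$ at $\tau=\tau_m$. Write $\chi(y)=\int\hat\chi(\eta)e(\eta y)\,d\eta$. The Fresnel integral gives, uniformly in $z\in\mathbb R$,
\begin{align*}
\int e\Big(\frac\tau2y^2-zy\Big)\chi(y)\,dy
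&=\frac{e(\frac18)}{\tau^{1/2}}\,e\Big(-\frac{z^2}{2\tau}\Big)\int\hat\chi(\eta)\,e\Big(\frac{z\eta}\tau-\frac{\eta^2}{2\tau}\Big)d\eta\\
&=\frac{e(\frac18)}{\tau^{1/2}}\,e\Big(-\frac{z^2}{2\tau}\Big)\Big(\chi\Big(\frac z\tau\Big)+O(\tau^{-1})\Big).
\end{align*}
Expand $G$ in $J_j$, and apply this to the $\ell$-th term with $z=z_\ell=\lambda x_j-\ell r/M$. By \eqref{2.11} we have $|z_\ell|\leq2r\leq2\tau$, so $\chi(z_\ell/\tau)=1$. Moreover
$$
-\frac{z_\ell^2}{2\tau}=-\frac{\lambda^2x_j^2}{2\tau}+\frac{\lambda r}{M\tau}\,x_j\ell-\frac{r^2}{2M^2\tau}\,\ell^2 .
$$
By \eqref{2.12}, the last term cancels the phase $\ell^2/M$ of $G$ modulo $1$. Also by \eqref{2.12},
$$
\frac{\lambda r}{M\tau}=\frac rM+\frac{r^2}{\delta M\tau}=\frac rM+\frac2\delta+\frac{2Mm}\delta .
$$
It follows that
\be\label{2.14}
|J_j|=(M\tau_m)^{-1/2}\Big|\sum_{\ell=1}^Me\big(\ell\,\omega_j(m)\big)+O(M/r)\Big|,
\ee
where $\omega(m)=(\omega_2(m),\ldots,\omega_n(m))\in\mathbb T^{n-1}$ is given by
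$$
\omega(m)=\gamma+\Big(\frac rM+\frac2\delta\Big)x'+m\,\frac{2M}\delta\,x' .
$$
Suppose that some $m\in W$ satisfies
\be\label{2.15}
\|\omega_j(m)\|_{\mathbb T}\leq\frac1{8M}\qquad(j=2,\ldots,n).
\ee
Then every term of the sum in \eqref{2.14} has real part at least $2^{-1/2}$, so $|J_j|\gtrsim(M/r)^{1/2}$. By \eqref{2.7} and \eqref{2.10}, for $\lambda=R+\tau_m$,
\be\label{2.16}
|T_\lambda F_\gamma(x)|\gtrsim R^{n/2}\,r^{-1/2}\,(M/r)^{(n-1)/2}=A .
\ee

This happens with probability bounded below. Fix $x_1\in[2D\delta,3D\delta]$, and let $x'\in[0,\delta]^{n-1}$ and $\gamma\in\mathbb T^{n-1}$ be independent and uniformly distributed. For $m\neq m'$ the difference
$$
\omega(m)-\omega(m')=2M(m-m')\,x'/\delta
$$
depends only on $x'$. It is uniform on $\mathbb T^{n-1}$, because $2M(m-m')$ is a nonzero integer. Conditionally on $x'$, the point $\omega(m')$ is uniform as well. Thus the $\omega(m)$ are uniform and pairwise independent. Let $Z$ be the number of $m\in W$ satisfying \eqref{2.15}. By \eqref{2.13},
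$$
\mu:=\mathbb EZ=(4M)^{1-n}\,\#W\gtrsim1,\qquad\mathbb EZ^2\leq\mu+\mu^2 .
$$
The Cauchy--Schwarz inequality now gives
\be\label{2.17}
\mathbb P(Z>0)\geq\frac\mu{1+\mu}\geq c>0,
\ee
with $c$ independent of $x_1$ and $M$.

We can now define the example. For integers $|\nu|\leq2P$ choose $a'_\nu\in[-2,2]^{n-1}$ and $\gamma^\nu\in\mathbb T^{n-1}$, all independently and uniformly. Put
\be\label{2.18}
f(y)=\sum_{|\nu|\leq2P}F_{\gamma^\nu}(y-a_\nu),\qquad a_\nu=\Big(\frac\nu P,\,a'_\nu\Big).
\ee
The $\nu$-th term is supported in the set
$$
\Big\{y:\ \Big|y_1-D-\frac\nu P\Big|\leq\frac{r^{-1/2}}{10},\quad|y_j|\leq5\ \text{ for }j\geq2\Big\}.
$$
These slabs lie within distance $5\sqrt n$ of $(D,0,\ldots,0)$, and they are disjoint because $P\leq r^{1/2}$. By \eqref{2.5}, for every choice of the random parameters,
\be\label{2.19}
\|f\|_p+R^{-1}\|\nabla f\|_p\lesssim\big(Pr^{-1/2}\big)^{1/p}.
\ee

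Fix $x\in B(0,1)$. Call $\nu$ \emph{good for $x$} if $x-a_\nu\in Q$ and, for the point $x-a_\nu$ and the parameter $\gamma^\nu$, some $m\in W$ satisfies \eqref{2.15}. There are at least $\delta P/2$ indices $\nu$ with $x_1-\nu/P\in[2D\delta,3D\delta]$, and they all satisfy $|\nu|\leq2P$. For each of them, $x'-a'_\nu$ falls in $[0,\delta]^{n-1}$ with probability $(\delta/4)^{n-1}$, and conditionally on this event it is uniform there. By \eqref{2.17} and independence,
\be\label{2.20}
\mathbb P(\text{no $\nu$ is good for }x)\leq\exp(-c'\delta^nP)\leq\exp\big(-c'(\log M)^2\big).
\ee

Suppose that $\nu$ is good for $x$, and let $\lambda=R+\tau_m$ be the corresponding value. By \eqref{2.16}, the $\nu$-th term of \eqref{2.18} contributes $\gtrsim A$ in absolute value to $T_\lambda f(x)$. The other terms do not interfere. Indeed, \eqref{2.9} holds with $x_1-\nu/P$ in place of $x_1$, so for $\nu'\neq\nu$
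$$
\Big|\tau_mD-\lambda\Big(x_1-\frac{\nu'}P\Big)\Big|\geq\frac RP-r^{1/2}\geq(\delta^{-1}-1)\,r^{1/2}.
$$
By \eqref{2.7} and \eqref{2.8}, their total contribution is $O_N(PR^{n/2}\delta^N)$. As $u>0$, this is $o(1)$ for $N$ large enough. Hence
\be\label{2.21}
\sup_{R\leq\lambda\leq2R}|T_\lambda f(x)|\gtrsim A .
\ee

Finally, take an $R^{-n-1}$-dense subset of $B(0,1)$ with $M^{O(1)}$ elements. By \eqref{2.20}, for large $M$ the random parameters can be fixed so that every point of this subset has a good index, and therefore satisfies \eqref{2.21}. Since $T_\lambda$ is a convolution,
$$
\|\nabla T_\lambda f\|_\infty\leq\lambda^{n/2}\|\nabla f\|_1\lesssim R^{n/2+1}\qquad(R\leq\lambda\leq2R).
$$
So \eqref{2.21} holds, with a smaller constant, for all $x\in B(0,1)$. From \eqref{2.19}, \eqref{2.3} and \eqref{2.2} we obtain
\be\label{2.22}
\inf_{x\in B(0,1)}\ \sup_{R\leq\lambda\leq2R}\frac{|T_\lambda f(x)|}{\|f\|_p+R^{-1}\|\nabla f\|_p}\gtrsim\frac A{(Pr^{-1/2})^{1/p}}\gtrsim\frac{R^{\sigma(u)}}{\log R}.
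\ee
Let $M\to\infty$ through the integers, take $R_k=4\pi R$, and let $f_k$ be $f$ divided by the denominator on the left of \eqref{2.22}. The range $R\leq\lambda\leq2R$ corresponds to $\frac1{2R_k}\leq t\leq\frac1{R_k}$. Since $\sigma(u)>s$, this proves Proposition \ref{P1}.\qed

\section{Divergence at every point}

It remains to deduce Corollary \ref{C2}. Fix $s<s_1<s_2<s(n,p)$. Let $B_1,B_2,\ldots$ be balls of radius $1$ such that each point of $\mathbb R^n$ lies in infinitely many of them. Apply Proposition \ref{P1}, with exponent $s_2$, to each $B_k$ in turn. We get an increasing sequence $R_k\geq1$ and smooth functions $h_k$, supported in $B(0,6\sqrt n)$, with $\|h_k\|_p\leq1$, $\|\nabla h_k\|_p\leq R_k$ and
\be\label{3.1}
\inf_{x\in B_k}\ \sup_{\frac1{2R_k}\leq t\leq\frac1{R_k}}|e^{it\Delta}h_k(x)|\geq R_k^{s_2}.
\ee
Each $R_k$ can be taken as large as we like in terms of the earlier choices. We require
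\be\label{3.2}
2^{-k}R_k^{s_2-s_1}\geq k+\sum_{j<k}\sup_{t>0}\|e^{it\Delta}h_j\|_\infty,\qquad R_k^{s_1}\geq R_{k-1}^{n/2}.
\ee
The suprema here are finite because $\hat h_j\in L^1$. Set
$$
f=\sum_{k\geq1}2^{-k}R_k^{-s_1}h_k .
$$
The series converges in $L^p$, and $f$ has compact support. For $v\in\mathbb R^n$,
$$
\|h_k(\cdot+v)-h_k\|_p\leq\min(2,R_k|v|)\leq2(R_k|v|)^{s_1}.
$$
Hence $\|f(\cdot+v)-f\|_p\leq2|v|^{s_1}$, and $f\in W^{s,p}$ because $s<s_1$.

Let $x\in B_k$ and $\frac1{2R_k}\leq t\leq\frac1{R_k}$. By \eqref{1.1} and the second condition in \eqref{3.2}, the terms with $j>k$ contribute to $|e^{it\Delta}f(x)|$ at most
$$
\sum_{j>k}2^{-j}R_j^{-s_1}R_k^{n/2}\|h_j\|_1\leq C_n .
$$
Together with \eqref{3.1} and the first condition in \eqref{3.2}, this gives
$$
\sup_{0<t\leq1/R_k}|e^{it\Delta}f(x)|\geq k-C_n\qquad(x\in B_k).
$$
Every $x\in\mathbb R^n$ belongs to infinitely many $B_k$, and \eqref{1.5} follows.\qed

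\end{document}
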